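\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[SBV regularity of optimal maps]{SBV regularity of optimal transport maps onto non-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derivative of the optimal transport map between two densities that are bounded away from zero and infinity has no Cantor part,
in every dimension and with no convexity assumption on the domains. It suffices that the target is piecewise $C^{1,1}$, or, in two dimensions,
that its boundary has finite length. We also prove higher integrability estimates that hold across the singular set.
Examples show that a Cantor part can appear if the target is irregular, or if the quadratic cost is replaced by another smooth cost.
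\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the derivatives of optimal transport maps whose target is not convex. Let $\Omega$ and $\Omega^*$ be bounded open sets in $\R^n$, $n \geq 2$,
and let $f$ and $g$ be probability densities on these sets. We consider convex functions $u$ such that
\begin{equation}\label{OT}
 (\nabla u)_{\#}(f\,dx) = g\,dy, \qquad \lambda \leq f \leq \lambda^{-1} \text{ in } \Omega, \qquad \lambda \leq g \leq \lambda^{-1} \text{ in } \Omega^*.
\end{equation}
By Brenier's theorem (\cite{B}) such a function exists, and $T = \nabla u$ is the optimal map for the quadratic cost. Since $u$ is convex, $DT = D^2u$ is a measure. It splits
into an absolutely continuous part, a jump part and a Cantor part:
$$DT = \nabla T\,dx + (T^+ - T^-) \otimes \nu\, \HH^{n-1}|_{J} + D^cT.$$
One says that $T$ is in $SBV$ if $D^cT = 0$.

When $\Omega^*$ is convex, only the first term is present. Caffarelli (\cite{C}) showed that $T$ is locally H\"{o}lder continuous, and De Philippis and Figalli (\cite{DF1}) showed that it is
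locally $W^{1,1}$. The integrability of $\nabla T$ was then raised to $L^{1+\epsilon}$ in \cite{DFS} and \cite{S}.

When $\Omega^*$ is not convex, $T$ can jump even if all the data are smooth (\cite{C}). The reason is that the Monge-Amp\`{e}re equation for the dual potential degenerates outside of $\Omega^*$.
Degenerate equations allow worse behavior than jumps: Mooney (\cite{M2}) constructed a solution to $\det D^2v \leq 1$ in the plane whose Hessian has a Cantor part.
The right hand side of that example is supported on a fractal set. This raises the question of whether a Cantor part can appear in (\ref{OT}) when the domains are regular.

The known results describe the singular set rather than the measure $DT$. Figalli (\cite{F1}) for $n = 2$, and Figalli and Kim (\cite{FK}) in general, proved that $T$ is a homeomorphism
outside of a relatively closed null set. For smooth domains and smooth densities, Chen, Li, Li, Liu and Wu (\cite{CLLLW}) recently showed that this set has Hausdorff dimension at most $n-1$.
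This does not answer the question, because a set of dimension $n-1$ can carry a Cantor part. The discontinuities are studied further in \cite{KM}, \cite{CL} and \cite{McR}.
Sobolev estimates for some non-convex planar domains appear in \cite{MoR} and \cite{HL}; see also \cite{RS} for recent work on the planar problem.

Here we show that $T$ is in $SBV$, in all dimensions and for measurable densities, under a mild condition on $\partial \Omega^*$.
We call a set a \emph{DC graph} if in some orthonormal coordinates it has the form
$$\{y_n = \gamma_1(y') - \gamma_2(y')\}, \qquad \gamma_1,\,\gamma_2 : \R^{n-1} \rightarrow \R \text{ convex}.$$

The argument runs as follows. A Cantor part can only live on points that are sent to $\partial \Omega^*$, at which both $u$ and the dual potential $v$ are differentiable. We bound the Hessian measure of these
points by the Monge-Amp\`{e}re measure that $v + |y|^2/2$ gives to their image. We then add to this function a one-parameter family of convex functions that agree on a piece of $\partial \Omega^*$,
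but cross it with different slopes. The resulting gradient images are all at least as large as the original one, and they are pairwise disjoint. Hence the original one has measure zero.

Our main result is the following.

\begin{thm}\label{Main}
 Let $u$ solve $(\ref{OT})$. Assume that $\partial \Omega^*$ is covered by countably many DC graphs, or that $n = 2$ and $\partial \Omega^*$ has $\sigma$-finite length.
 Then $T \in SBV(\Omega)$. In particular, $T$ is $W^{1,1}$ in any open subset of $\Omega$ where it is continuous.
\end{thm}

\begin{rem}
 Nothing is assumed about $\partial \Omega$. Finitely many DC graphs suffice if $\Omega^*$ is a $C^{1,1}$ domain or a polyhedron, or if it is built from $C^{1,1}$ domains and convex sets by finitely
 many unions, intersections and differences.
\end{rem}

\begin{rem}
 Some condition on $\partial \Omega^*$ is necessary. In addition, Theorem \ref{Main} does not extend to general smooth costs, in contrast with the partial regularity theory (\cite{DF2}).
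 There is a smooth, twisted and nondegenerate cost for which the optimal map between uniform densities on smooth domains is a homeomorphism that is not $W^{1,1}$. See Section \ref{Examples}.
\end{rem}

Our second result is quantitative. It is a version of the estimates in \cite{DF1}, \cite{DFS} and \cite{S} that holds across the singular set, and it also controls the small jumps.

\begin{thm}\label{Estimate}
 Let $u$ solve $(\ref{OT})$, where $\Omega$ and $\Omega^*$ are Lipschitz domains. If $n \geq 3$, assume also that $\partial \Omega^*$ is covered by finitely many DC graphs.
 Then for every compact $K \subset \Omega$,
 $$\int_K |\nabla T| \log^{\epsilon}(2 + |\nabla T|)\,dx + \int_{J \cap K} |T^+ - T^-|^{1-\epsilon}\,d\HH^{n-1} \leq C.$$
 If $n = 2$, then in addition $\int_K |\nabla T|^{1+\epsilon}\,dx \leq C$.
 Here $\epsilon > 0$ depends only on $n,\,\lambda,\,\Omega$ and $\Omega^*$, and $C$ depends also on $K$.
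\end{thm}

\begin{rem}
 These bounds are the hypotheses of the closure theorem in $SBV$ (\cite[Theorem 4.7]{AFP}). Thus, along a convergent sequence of such maps with fixed $\lambda$, $\Omega$ and $\Omega^*$, the absolutely continuous parts and the jump parts
 of the derivatives converge separately (weakly, and locally in $\Omega$).
\end{rem}

\begin{rem}
 For $n \geq 3$ we do not know whether Theorem \ref{Main} holds for all Lipschitz targets, or whether the logarithm in Theorem \ref{Estimate} can be replaced by a power.
\end{rem}

In Section \ref{Prelim} we fix notation and state the results that we quote. In Section \ref{Cantor} we prove the key lemma and Theorem \ref{Main}.
In Section \ref{Strict} we obtain a modulus of strict convexity for $u$, and in Section \ref{Quant} we combine it with the key lemma to prove Theorem \ref{Estimate}.
Section \ref{Examples} contains the examples.

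\section{Preliminaries}\label{Prelim}
After a dilation we may assume that the closures of $\Omega$ and $\Omega^*$ lie in the interior of $B := \overline{B_{1/2}}$. We extend $f$ and $g$ by zero.
By Kantorovich duality we may choose $u$ and a dual potential $v$, without changing $T$, so that on all of $\R^n$
$$u(x) = \max_{y \in B}\,(x \cdot y - v(y)), \qquad v(y) = \max_{x \in B}\,(x \cdot y - u(x)).$$
Then $\nabla v$ pushes $g$ forward to $f$, and the roles of $u$ and $v$ are symmetric. On $B \times B$ we let
$$\psi(x,y) = u(x) + v(y) - x \cdot y \geq 0.$$
This function is convex and $1$-Lipschitz in each variable. For $x,\,y \in B$, the conditions $\psi(x,y) = 0$, $y \in \partial u(x)$ and $x \in \partial v(y)$ are equivalent.
If $\psi(x,y) = \psi(\bar x,\bar y) = 0$ then
\begin{equation}\label{Cross}
 \psi(\bar x,y) + \psi(x,\bar y) = (x - \bar x) \cdot (y - \bar y) \leq \min\{|x - \bar x|,\,|y - \bar y|\}.
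\end{equation}
The sections of $u$ and $v$ are the compact convex sets
$$S(y,h) = \{x \in B: \psi(x,y) \leq h\}, \qquad S^*(x,h) = \{y \in B: \psi(x,y) \leq h\}.$$

For Borel sets $E \subset B$ we have $\int_E f = \int_{\partial u(E)} g$, so
\begin{equation}\label{Mass}
 \lambda^2 |E \cap \Omega| \leq |\partial u(E) \cap \Omega^*| \leq \lambda^{-2}|E \cap \Omega|.
\end{equation}
In particular, $\det D^2u \geq \lambda^2$ in $\Omega$ in the Alexandrov sense, and $\det D^2u \leq \lambda^{-2}$ in any open subset of $\Omega$ that $\partial u$ sends into $\Omega^*$.

We use three elementary facts about convex functions (see e.g. \cite{F2} for background). If $w$ and $\chi$ are convex and $E$ is Borel, then
\begin{equation}\label{Superadd}
 |\partial (w + \chi)(E)| \geq |\partial w(E)|, \qquad \Delta w(E) \leq |\partial (w + |\cdot|^2/2)(E)|.
\end{equation}
Both are pointwise inequalities for smooth functions, and they follow in general from the weak continuity of the Monge-Amp\`{e}re measure. When $n = 2$, restricting to vertical lines gives
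\begin{equation}\label{Slice}
 \partial_{22}w(E) = |\{(x_1,y_2): x \in E,\, y \in \partial w(x)\}|.
\end{equation}

The set where a convex function is not differentiable has $\sigma$-finite $\HH^{n-1}$ measure (\cite{Z}), and the Cantor part of a $BV$ map does not charge such sets (\cite[Proposition 3.92]{AFP}).
Finally, we need two regularity theorems for Alexandrov solutions.

\begin{thm}[Mooney, \cite{M1}]\label{PartialReg}
 Assume that $\det D^2w \geq c > 0$ in a ball. Then at $\HH^{n-1}$-almost every point, $w$ has a supporting plane that touches its graph only at that point.
\end{thm}

\begin{thm}[De Philippis-Figalli-Savin, \cite{DFS}]\label{Sobolev}
 Assume that $\lambda^2 \leq \det D^2w \leq \lambda^{-2}$ in a convex domain $U$ with $B_1 \subset U \subset B_n$, and that $w|_{\partial U} = 0$.
 Then the $W^{2,1+\epsilon_0}$ norm of $w$ in $\{w < \frac{1}{2}\min w\}$ is at most $C$, where $\epsilon_0 > 0$ and $C$ depend only on $n$ and $\lambda$.
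\end{thm}

\section{The Cantor Part}\label{Cantor}
From now on we let
$$w(y) = v(y) + |y|^2/2.$$
If $x \in B$ and $y \in \partial u(x)$, then $x + y \in \partial w(y)$. It follows from (\ref{Superadd}) that
\begin{equation}\label{Minty}
 \Delta u(E) \leq |\partial w(\partial u(E))| \quad \text{ for Borel } E \subset B.
\end{equation}
(Passing to the variable $x + y$ is Minty's device, see \cite{AA}. The function $u + |x|^2/2$ is also central in \cite{M1}.)

The key lemma says that the Monge-Amp\`{e}re measure of $w$ cannot concentrate near a DC graph unless $\nabla v$ oscillates.

\begin{lem}\label{KeyLemma}
 Let $\phi(y) = y_n - \gamma_1(y') + \gamma_2(y')$, with $\gamma_1$ and $\gamma_2$ convex. Let $t \geq 0$, and let $F \subset B \cap \{|\phi| \leq t\}$ be a compact set at each point of which $v$ is differentiable. Then
 $$|\partial w(F)| \leq C(\phi)\,\delta,$$
 where
 $$\delta = \sqrt{2t} + \sup\left\{|\nabla v(y) - \nabla v(\bar y)| : y,\,\bar y \in F,\ |y - \bar y| \leq \sqrt{2t}\right\}.$$
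 In particular, $|\partial w(F)| = 0$ if $t = 0$.
\end{lem}

\begin{proof}
For $s \in [0,1]$ let
$$w_s = w + \gamma_1 + s\phi = w + (1-s)\gamma_1 + s(y_n + \gamma_2).$$
Since $w_s - w$ is convex, (\ref{Superadd}) gives $|\partial w_s(F)| \geq |\partial w(F)|$. Furthermore, the compact sets $\partial w_s(F)$ all lie in a ball whose radius depends only on $\gamma_1$ and $\gamma_2$.

Assume that $z \in \partial w_s(y) \cap \partial w_{\bar s}(\bar y)$ for some $y,\,\bar y \in F$. By uniform convexity,
\begin{align*}
 w_s(\bar y) &\geq w_s(y) + z \cdot (\bar y - y) + |y - \bar y|^2/2, \\
 w_{\bar s}(y) &\geq w_{\bar s}(\bar y) + z \cdot (y - \bar y) + |y - \bar y|^2/2.
\end{align*}
Adding these we get
$$|y - \bar y|^2 \leq (s - \bar s)(\phi(\bar y) - \phi(y)) \leq 2t.$$
On each line in the $e_n$ direction, $w_s$ differs from $w + sy_n$ by a constant. Thus
$$z_n = \partial_n w(y) + s = \partial_n w(\bar y) + \bar s,$$
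and we conclude that $|s - \bar s| \leq \delta$.

The sets $\partial w_s(F)$ are therefore disjoint for parameters that differ by more than $\delta$. If $\delta > 0$ we can choose at least $1/\delta$ such parameters, and if $\delta = 0$ we can choose as many as we like.
The lemma follows by comparing volumes.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Let $R$ be the Borel set of points $x \in \Omega$ such that $u$ is differentiable at $x$ and $v$ is differentiable at $\nabla u(x)$. The second condition says that the tangent plane to $u$ at $x$
touches only at $x$. By Theorem \ref{PartialReg}, $\Omega \backslash R$ has $\sigma$-finite $\HH^{n-1}$ measure, so $D^cT$ is concentrated on $R$.
On $R$ the map $\nabla u$ is continuous and injective, and it takes values in $\overline{\Omega^*}$.

If $x \in R$ and $\nabla u(x) \in \Omega^*$, then $\partial u$ sends a neighborhood of $x$ into $\Omega^*$. In this neighborhood we have $\lambda^2 \leq \det D^2u \leq \lambda^{-2}$.
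The sections $S(\nabla u(x),h)$ shrink to $x$ as $h \rightarrow 0$, so $u$ is $W^{2,1}$ near $x$ by Theorem \ref{Sobolev}. Hence $D^cT$ is concentrated on $R \cap \{\nabla u \in \partial \Omega^*\}$.
It is enough to show that $\Delta u(E) = 0$ for every compact subset $E$ of this set.

{\bf The case of DC graphs:} Let the DC graphs $H_1,\,H_2,\dots$ cover $\partial \Omega^*$. Lemma \ref{KeyLemma} applies with $t = 0$ to each of the compact sets $\nabla u(E) \cap H_i$. By (\ref{Minty}),
$$\Delta u(E) \leq \sum_i |\partial w(\nabla u(E) \cap H_i)| = 0.$$

{\bf The case $n = 2$:} A set of $\sigma$-finite length meets almost every horizontal line in a countable set (\cite[Theorem 7.7]{Ma}). Since $\nabla u$ is injective on $E$,
the set $E \cap \{\partial_2u = p\}$ is countable for almost every $p$. By Fubini's theorem, the compact set $\{(x_1,\partial_2u(x)): x \in E\}$ has zero area, so $\partial_{22}u(E) = 0$ by (\ref{Slice}).
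In the same way $\partial_{11}u(E) = 0$.
\end{proof}

\begin{rem}
 The densities may degenerate at the boundary. The proof only uses that $f$ is locally bounded between positive constants in $\Omega$, and that $g$ is bounded above and locally bounded away from zero in $\Omega^*$.
\end{rem}

\section{A Strict Convexity Result}\label{Strict}
To use Lemma \ref{KeyLemma} with $t > 0$ we need a modulus of continuity for $\nabla v$ up to $\partial \Omega^*$. In this section we obtain one by showing that the sections of $u$ shrink at a power rate.

As in \cite{C} and \cite{JS}, we compare the mass of a section with that of its gradient image. Those arguments rely on the doubling of $g$ on convex sets, which fails here.
We use instead that subsets of $\Omega^*$ can be translated inside of $\Omega^*$ in certain directions. We apply this to a section that maximizes a suitable quantity, which gives control of all larger sections.
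In this section $c$ and $C$ depend only on $n,\,\lambda$ and $\Omega^*$, and $k = 2n^2 + n + 1$.

\begin{prop}\label{StrictConvexity}
 Assume that $\Omega^*$ is a Lipschitz domain. Let $B_d(x_0) \subset \Omega$, and let $x_0 \in S(y,h)$ with $y \in B$ and $h \leq 1$. Then
 \begin{equation}\label{Explicit}
  \diam S(y,h) \leq Ch^{cd^k}.
 \end{equation}
 Furthermore, there exists $\alpha(n,\lambda,\Omega^*) \in (0,1)$ such that
 \begin{equation}\label{Universal}
  \diam S(y,h) \leq C(d)h^{\alpha}.
 \end{equation}
\end{prop}

\begin{proof}
Since $\Omega^*$ is Lipschitz, it is a finite union of open sets $U_i$ with the following property. There exist $t_0 > 0$ and, for each $i$, a basis $\mathcal{E}_i$ of unit vectors such that
$$U_i + te \subset \Omega^* \quad \text{ for all } \quad e \in \mathcal{E}_i, \quad 0 \leq t \leq t_0.$$
For a convex set $S \subset B$, let $\ell(S)$ be the average of its widths in the directions $e \in \bigcup_i \mathcal{E}_i$. Then $c \diam S \leq \ell(S) \leq \diam S \leq 1$.

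Fix $h_0 \in (0,1]$ and $M \geq n+1$. Among all sections $S(y,h)$ that contain $x_0$, with $y \in B$ and $h \geq h_0$, choose one that maximizes
$$\Phi = \frac{\ell(S(y,h))^M\,|S(y,h)|}{h^{n+1}}.$$
A maximizer exists by compactness. Call it $S = S(y_0,h)$ and let $\ell = \ell(S)$. If a section $S' = S(y,\kappa h)$ with $\kappa \geq 1$ contains $S$, then maximality gives
\begin{equation}\label{Maximality}
 |S'| \leq \kappa^{n+1}|S|, \qquad \ell(S') \leq \kappa^{\frac{n+1}{M}}\ell \leq \ell + \frac{n+1}{M}\kappa\ell.
\end{equation}

Let $Q$ be a closed ellipsoid and $L \geq 2$ a number such that
$$2Q \subset S \cap \Omega, \qquad S \subset LQ,$$
where dilations are about the center of $Q$. By John's lemma applied to $x_0 + \frac{d}{2}(S - x_0)$, we can always take $L = 8n/d$. If $S \subset B_d(x_0)$ we can take $L = 2n$. We claim that
\begin{equation}\label{Claim}
 \text{if } M \geq C_0L^k, \quad \text{ then } \quad h \geq c\ell/M,
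\end{equation}
provided $C_0$ is large.

{\bf Step 1: Disjoint translates.} Let $y \in \partial u(\bar x)$ for some $\bar x \in Q$. The convex function $\psi(\cdot,y_0)$ lies between $0$ and $h$ on $2Q$, and $y - y_0$ is a subgradient at $\bar x$.
Thus $|(y - y_0) \cdot (x - \bar x)| \leq (L+1)h$ for $x \in LQ$. For $x \in S$ we get
\begin{equation}\label{Contain}
 0 \leq \psi(x,y) = \psi(x,y_0) - \psi(\bar x,y_0) - (y - y_0) \cdot (x - \bar x) \leq 2Lh.
\end{equation}

By (\ref{Mass}), for some $i$ the set $A = \partial u(Q) \cap U_i$ satisfies $|A| \geq c|Q|$. Choose $e \in \mathcal{E}_i$ so that $S$ has width at least $c\ell$ in the direction $e$.
If $y$ and $y + te$ are both in $A$, then by (\ref{Contain}) the function
$$\psi(x,y) - \psi(x,y + te) = te \cdot x + \text{const.}$$
oscillates by at most $4Lh$ on $S$. Hence $|t| < \tau := CLh/\ell$, and the sets $A + j\tau e$, $j \in \mathbb{Z}$, are pairwise disjoint.

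Let $N = \lceil C_1L^{n(2n+1)} \rceil$, with $C_1$ to be chosen. If $N\tau > t_0$, then $h \geq c\ell/(NL)$, which gives (\ref{Claim}) for $C_0 \geq 2C_1$. So assume that $N\tau \leq t_0$. Then the sets $A + j\tau e$
with $1 \leq j \leq N$ lie in $\Omega^*$. We will show that they have too much mass.

{\bf Step 2: Preimages of the translates.} Let $y \in A$, $0 \leq t \leq N\tau$ and $x \in \partial v(y + te)$. Define $\kappa$ by
$$\kappa h = \max\{\psi(x,y),\,2Lh\}.$$
By (\ref{Contain}), the section $S' = S(y,\kappa h)$ contains both $S$ and $x$. Let $x^+$ be a point of $S$ at which $e \cdot x^+$ is largest. Every width of $S'$ is at least the corresponding width of $S$, so (\ref{Maximality}) gives
$$e \cdot (x - x^+) \leq C(\ell(S') - \ell) \leq C\kappa\ell/M.$$
Since $y + te \in \partial u(x)$, we conclude that
$$\psi(x,y) \leq \psi(x^+,y) + te \cdot (x - x^+) \leq 2Lh + \frac{CNL}{M}\kappa h.$$
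For $C_0$ large depending on $C_1$, the last term is at most $\kappa h/2$. Thus $\kappa \leq 4L$, and by (\ref{Maximality}) we have $|S'| \leq CL^{2n+1}|Q|$. Since $S'$ is convex and contains $Q$ and $x$, it follows that
$$x \in CL^{2n+1}Q.$$
This ellipsoid does not depend on $y$ or $t$. By (\ref{Mass}),
$$cN|Q| \leq N|A| \leq CL^{n(2n+1)}|Q|,$$
with constants that do not depend on $C_0$ or $C_1$. This is false for $C_1$ large, which proves (\ref{Claim}).

{\bf Step 3: Conclusion.} If $h \geq c\ell/M$, then the maximum of $\Phi$ is at most $CM^{n+1}$. Every section of height $h_0$ has volume at least $ch_0^n$, since $\psi(\cdot,y)$ is $1$-Lipschitz and vanishes somewhere in $B$.
Hence the sections of height $h_0$ that contain $x_0$ satisfy
$$\ell(S(y,h_0)) \leq (CM^{n+1}h_0)^{1/M} \leq Ch_0^{1/M}.$$
Taking $M = C_0(8n/d)^k$ we obtain (\ref{Explicit}).

Now take $M = C_0(2n)^k$. If the maximizer lies in $B_d(x_0)$, then (\ref{Claim}) applies with $L = 2n$, and $\Phi \leq C$. If not, its diameter is at least $d$, so its height is at least $c(d)$ by (\ref{Explicit}),
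and $\Phi \leq C(d)$. In both cases we obtain (\ref{Universal}) with $\alpha = 1/M$.
\end{proof}

\begin{rem}\label{Dual}
 If $\Omega$ is Lipschitz, then by symmetry $\diam S^*(x,h) \leq Ch^{ct^k}$ whenever $S^*(x,h)$ contains the center of a ball $B_t(y) \subset \Omega^*$, with constants that now depend on $\Omega$.
 In particular, if $\partial u(x)$ meets $\Omega^*$ for some $x \in B$, then it is a single point.
\end{rem}

\section{Estimates Across the Singular Set}\label{Quant}
In this section we assume the hypotheses of Theorem \ref{Estimate} and fix a compact set $K \subset \Omega$. The constants $c$ and $C$ may depend on $K$, but the exponents $\alpha,\,\epsilon_0,\,m$ and $\epsilon$ do not.
We first estimate $D^2u$ where $\nabla u$ is close to $\partial \Omega^*$, then where it is far from $\partial \Omega^*$, and finally we balance the two estimates.

By (\ref{Cross}) and (\ref{Universal}),
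\begin{equation}\label{Holder}
 |x - \bar x| \leq C|y - \bar y|^{\alpha} \quad \text{ if } \quad x \in K \quad \text{ and } \quad \psi(x,y) = \psi(\bar x,\bar y) = 0.
\end{equation}
In particular, $v$ is differentiable at each point of the compact set $\partial u(K)$.

\subsection{Gradients Near the Boundary}
For $t \in (0,1]$ let
$$K_t = \{x \in K: \partial u(x) \subset B_t(y) \text{ for some } y \in \partial \Omega^*\}.$$

\begin{lem}\label{Layer}
 We have $\Delta u(K_t) \leq Ct^{\alpha/2}$.
\end{lem}
\begin{proof}
Assume first that $\partial \Omega^*$ is covered by finitely many DC graphs $\{\phi_i = 0\}$, with $\phi_i$ as in Lemma \ref{KeyLemma}. Then $\partial u(K_t)$ is covered by the compact sets
$F_i = \partial u(K) \cap \{|\phi_i| \leq Ct\}$. Lemma \ref{KeyLemma} and (\ref{Holder}) give $|\partial w(F_i)| \leq Ct^{\alpha/2}$, and the result follows from (\ref{Minty}).

Now let $n = 2$, and cover $\partial \Omega^*$ by finitely many Lipschitz graphs. Let $H$ be one of them, and let $E$ be the set of $x \in K$ such that $\partial u(x) \subset B_t(y)$ for some $y \in H$.
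Choose coordinates in which $H = \{y_1 = \gamma(y_2)\}$. Two points of $\partial u(E)$ with the same second coordinate are at most $Ct$ apart. By (\ref{Holder}), each horizontal line meets the set
$$\{(x_1,y_2): x \in E,\, y \in \partial u(x)\}$$
in a set of diameter at most $Ct^{\alpha}$. Thus $\partial_{22}u(E) \leq Ct^{\alpha}$ by (\ref{Slice}). After a small rotation $H$ is still a Lipschitz graph, so the same bound holds for the pure second derivative in another direction.
Since $D^2u \geq 0$, these two derivatives control $\Delta u(E)$.
\end{proof}

\subsection{Gradients Away from the Boundary}
Let $G_t$ be the set of points $x \in K$ at which $u$ is differentiable and $B_t(\nabla u(x)) \subset \Omega^*$. Almost every point of $K$ lies in $K_t \cup G_t$. For $c_0$ small, define
$$r(t) = \begin{cases}
          c_0\,t^{1 + 1/\alpha}, & n = 2, \\
          \exp(-t^{-k-1}), & n \geq 3.
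         \end{cases}
$$

\begin{lem}\label{Interior}
 There exists $m > 0$ such that for all $t$ small,
 $$\int_{G_t} |\nabla T|^{1+\epsilon_0}\,dx \leq Cr(t)^{-m}.$$
\end{lem}
\begin{proof}
Let $x \in G_t$, $y = \nabla u(x)$ and $r = r(t)$. We claim that
\begin{equation}\label{Trapped}
 S^*(x,r) \subset B_{t/2}(y).
\end{equation}
For $n \geq 3$ this follows from Remark \ref{Dual}, which bounds the diameter by $Ce^{-c/t}$.

Let $n = 2$. By (\ref{Holder}), for $t$ small $\partial v(B_t(y))$ lies in a fixed compact neighborhood of $K$ in $\Omega$. Applying (\ref{Holder}) to this neighborhood, we see that the $C^{\alpha}$ seminorm of $\nabla v$ in $B_t(y)$
is at most $C$. If (\ref{Trapped}) fails, then $\psi(x,\cdot) \leq r$ on a segment of length $t/2$ that starts at $y$. Let $\rho = r^{1/(1+\alpha)} \leq t/4$. For $\bar y$ on this segment and $|\xi| \leq \rho$ we have
$$\psi(x,\bar y + \xi) + \psi(x,\bar y - \xi) \leq 2\psi(x,\bar y) + C\rho^{1+\alpha} \leq Cr.$$
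Thus $0 \leq \psi(x,\cdot) \leq Cr$ on a rectangle of area $t\rho$ in $B_t(y)$. The gradient image of the concentric rectangle of half the size has area at most $Cr^2/(t\rho)$. Since $\det D^2v \geq \lambda^2$ in $\Omega^*$,
we get $t\rho \leq Cr$, that is, $t \leq Cr^{\alpha/(1+\alpha)}$. This is false for $c_0$ small, which proves (\ref{Trapped}).

For $t$ small we have $B_r(x) \subset \Omega$, and (\ref{Cross}) and (\ref{Trapped}) give $\partial u(B_r(x)) \subset \Omega^*$. Thus $\lambda^2 \leq \det D^2u \leq \lambda^{-2}$ in $B_r(x)$. Let $h = cr^{1/\alpha}$.
By (\ref{Universal}) and the Lipschitz bound for $\psi$,
$$B_h(x) \subset S(y,h) \subset B_{r/2}(x), \qquad B_{h/2}(x) \subset \{\psi(\cdot,y) < h/2\}.$$
The linear part of the affine map that normalizes $S(y,h)$ has norm at most $C/h$, and its inverse has norm at most $C$. Theorem \ref{Sobolev} therefore bounds the integral of $|D^2u|^{1+\epsilon_0}$ over $B_{h/2}(x)$
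by $C$ times a fixed power of $1/h$. Since $Ch^{-n}$ such balls cover $G_t$, the lemma follows.
\end{proof}

\subsection{Higher Integrability}
\begin{proof}[{\bf Proof of Theorem \ref{Estimate}}]
By Lemmas \ref{Layer} and \ref{Interior}, for $t$ small and $\Lambda > 0$ we have
$$\int_{K \cap \{|\nabla T| > \Lambda\}} |\nabla T|\,dx \leq Ct^{\alpha/2} + C\Lambda^{-\epsilon_0}r(t)^{-m}.$$
For $\Lambda$ large, choose $t$ so that $r(t)^m = \Lambda^{-\epsilon_0/2}$. For some $\epsilon > 0$, the right side is then at most $C\Lambda^{-2\epsilon}$ if $n = 2$, and at most $C(\log \Lambda)^{-2\epsilon}$ if $n \geq 3$.
Since $|D^2u|(K) \leq C$ by convexity, integrating in $\Lambda$ gives the estimates for $\nabla T$.

It remains to treat the jumps. At a point $x \in J$, the set $\partial u(x)$ is the segment from $T^-(x)$ to $T^+(x)$. Its endpoints lie in $\overline{\Omega^*}$, and by Remark \ref{Dual} they do not lie in $\Omega^*$.
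Thus $J \cap K \cap \{|T^+ - T^-| < t\} \subset K_t$, and Lemma \ref{Layer} gives
$$\int_{J \cap K \cap \{|T^+ - T^-| < t\}} |T^+ - T^-|\,d\HH^{n-1} \leq Ct^{\alpha/2}.$$
Summing over dyadic values of $t$, we obtain the estimate for the jumps with any $\epsilon < \alpha/2$.
\end{proof}

\section{Examples}\label{Examples}
We first observe that Theorem \ref{Main} fails for general open targets. Let $U$ be an open dense subset of $(0,1)$ of measure $1/2$, and let $\theta$ be the inverse of the increasing function $p \mapsto |U \cap (0,p)|$. Then
$$T(x) = (x',\theta(x_n))$$
is the optimal map between the uniform densities on $(0,1)^{n-1} \times (0,1/2)$ and $(0,1)^{n-1} \times U$. The function $\theta$ is continuous, $\theta' = 1$ almost everywhere, and $\theta$ increases by $1$ over an interval of length $1/2$.
Hence $D^cT \neq 0$.

The next example shows that the cost matters as well. Recall that a cost $c(x,y)$ is twisted if $D_xc$ is injective in $y$ and $D_yc$ is injective in $x$.

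\begin{prop}\label{CostExample}
 There exist a smooth twisted cost on $\R^2 \times \R^2$ with $\det D^2_{xy}c = 1$, and smooth bounded domains $\Omega$ and $\Omega^*$, such that the optimal map between the uniform densities on these domains
 is a homeomorphism that is not $W^{1,1}$. In particular, it is not in $SBV$.
\end{prop}
\begin{proof}
Let $\mathcal{C} \subset [0,1]$ be compact and nowhere dense, with positive measure. Let $Z(s,p) \geq 0$ be a smooth function that vanishes exactly on $\mathcal{C} \times \mathcal{C}$ and equals $1$ outside of $B_2$.
Choose smooth functions $\xi$ and $\eta$ with
$$\xi_{pp} = \eta_{ss} = Z.$$
The maps $X(s,p) = (s,\xi_p)$ and $Y(s,p) = (\eta_s,p)$ are smooth homeomorphisms of $\R^2$, and both have Jacobian $Z$. Thus $T = Y \circ X^{-1}$ preserves area, and $\Omega = X(B_3)$ and $\Omega^* = Y(B_3)$ are smooth domains. Let
$$c(x,y) = [\xi(x_1,y_2) - x_2y_2] + [\eta(x_1,y_2) - x_1y_1].$$
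This cost differs from $-x \cdot y$ by a function of $(x_1,y_2)$, so it is twisted and $\det D^2_{xy}c = 1$.

The first bracket is strictly convex in $y_2$. Its minimum over $y_2$ is a function $a(x)$, attained where $x_2 = \xi_p(x_1,y_2)$. Likewise, the minimum of the second bracket over $x_1$ is a function $b(y)$,
attained where $y_1 = \eta_s(x_1,y_2)$. Hence $c(x,y) \geq a(x) + b(y)$, with equality exactly on the graph of $T$. It follows that $T$ is the unique optimal map.

Finally, for $s \in \mathcal{C}$, the second component of $T(s,\cdot)$ sends the null set $\xi_p(s,\mathcal{C})$ onto $\mathcal{C}$. Thus the continuous map $T$ fails to be absolutely continuous on a set of vertical lines of positive measure,
so it is not $W^{1,1}$.
\end{proof}

\end{document}
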